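\documentclass[aps,pra,onecolumn,nofootinbib]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\cN}{\mathcal N}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\begin{document}

\title{Cooling Fermions by Adiabatic Demagnetization at Nonzero Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Adiabatic demagnetization is a proposed route to the antiferromagnetic regime of the Fermi-Hubbard model. Existing guarantees for it start from an exact ground state, whereas experiments start with a finite density of defects and gain more during the ramp. We prove that it succeeds under these conditions. For the half-filled model on any bipartite lattice, with any repulsion and any spin-dependent tunneling, lowering a staggered field from $h_0$ to $h$ multiplies the excess energy of \emph{any} state by at most $e\,h_0/h$, up to an additive error nearly proportional to the ramp speed. As a result, a linear ramp of duration $\tau$ to zero field leaves an excess energy per site $O(\sqrt{p+q}+\tau^{-1/2}\ln\tau)$. Here $p$ is the initial defect density and $q$ is the number of single-site errors per site during the ramp. The constants are explicit and do not depend on the size or dimension of the lattice. For the $SU(2)$-symmetric model, the protocol is equivalent to one with a uniform transverse field and opposite tunneling signs for the two spins. The proof rotates time and field together into a region where a Lee-Yang theorem applies.
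\end{abstract}

\maketitle

\section{Introduction}

Fermionic atoms in an optical lattice realize the Fermi-Hubbard model, but its most interesting physics lies at energies well below superexchange. One way to get there is to prepare a simple gapped state and deform it slowly into the state of interest \cite{Lubasch,Xu}.

Mirasola, Wall, and Hazzard \cite{MWH} proposed doing this by adiabatic demagnetization. A uniform field cannot be used directly, because it commutes with the Hubbard Hamiltonian, so they broke the spin symmetry with spin-dependent tunneling. Their simulations of a ten-site chain, started at zero entropy and evolved without heating, reached low-energy states of the resulting anisotropic model. Related proposals for spin models use a staggered field \cite{Sorensen,Ojekhile}.

Rigorous results have since appeared. A field is now known to open a gap in spin systems that obey the Lee-Yang theorem \cite{RT,BGLW}. Rayudu, Misawa, Zhao, and Takahashi \cite{RMZT} extended this to fermions, including the half-filled bipartite Hubbard model in a staggered field. Their gap bound gives ground-state energies in a time polynomial in the number of sites, given ideal preparation and evolution. Adiabatic theorems that are uniform in the volume are also available. They concern gapped ground states on finite-dimensional lattices \cite{BDF,BMY}, or weak perturbations of low-temperature states \cite{GLMP}.

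These results do not cover a sample with nonzero entropy per site that is ramped to a possibly gapless, strongly interacting point. Such a sample lies in a dense part of the spectrum, where the gap above the ground state gives no control. A single defect can spread over its whole light cone, and the changing field then does work on everything it has disturbed. Simulations of chains show that holes can destroy the antiferromagnet \cite{Lubasch}, although they also suggest that isolated errors in an adiabatic ramp are only weakly amplified \cite{Schiffer}.

We show that the amplification is bounded by the ratio of the initial and final fields, times a constant. The bound is an operator inequality, so it holds for mixed, correlated, and highly excited states, with no assumption of thermalization. It implies that a fixed ramp time reaches any prescribed energy density in a system of any size, provided the defect density and error rate are below size-independent thresholds. The target can be either the anisotropic model of Ref.~\cite{MWH} or the usual Hubbard model.

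Two ingredients of the proof are borrowed. The first is that imaginary-time evolution preserves zero-free polynomials, an idea due to Asano and to Suzuki and Fisher \cite{Asano} and developed in Refs.~\cite{WBGL,RMZT}. The second is the deformation of an adiabatic evolution into complex time or complex parameters \cite{Dykhne,GLMP,BMY}. The new step combines them to control real-time evolution on the whole Hilbert space. It uses neither a gap nor a Lieb-Robinson bound.

Section~\ref{sec:model} defines the model and derives its properties at complex parameters. Section~\ref{sec:ramps} states and proves the bounds on ramps. Section~\ref{sec:experiment} relates them to experiment, and Sec.~\ref{sec:conclusions} concludes.

\section{Spin-Anisotropic Hubbard Model}\label{sec:model}

Consider $N$ sites divided into two sublattices, labeled by $\xi_i=\pm1$. With $\hbar=1$, define
\begin{equation}
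K=-\sum_{i,j,\sigma}J^\sigma_{ij}c^\dagger_{i\sigma}c_{j\sigma},\qquad
V=\frac U2\sum_i(n_i-1)^2,\qquad
M=\sum_i\xi_iS^z_i .
\end{equation}
The matrices $J^\uparrow$ and $J^\downarrow$ are Hermitian and connect opposite sublattices, but are otherwise arbitrary. The interaction $V$, with $U\ge0$, is the Hubbard repulsion at chemical potential $U/2$. The lattice enters our bounds only through $W=\max_\sigma\|J^\sigma\|$, which is at most $2d\max_\sigma|J_\sigma|$ for nearest-neighbor tunneling in $d$ dimensions. We study
\begin{equation}
H(\lambda,h)=\lambda K+V-h\,(M-N/2),\qquad A(\lambda,h)=H(\lambda,h)-E(\lambda,h),
\end{equation}
where $E$ is the ground-state energy. Thus $\langle A\rangle$ is the excess energy, and the target Hamiltonian is $H(1,0)$.

Let $\ket0$ be the N\'eel product state with $M=N/2$. Set $a_{i\sigma}=c^\dagger_{i\sigma}$ for the modes occupied in $\ket0$, and $a_{i\sigma}=c_{i\sigma}$ for the others. Labeling the $2N$ modes by $\mu,\nu$, we have
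\begin{equation}\label{eq:H}
H(\lambda,h)=\frac\lambda2\sum_{\mu,\nu}\left(B_{\mu\nu}a^\dagger_\mu a^\dagger_\nu+\bar B_{\mu\nu}a_\nu a_\mu\right)+\frac U2\sum_i\Pi_i+\frac h2\,\cN .
\end{equation}
Here $B^T=-B$, $\|B\|=W$, and $\Pi_i$ projects onto the states in which exactly one $a$-mode of site $i$ is occupied. The operator $\cN=\sum_\mu a^\dagger_\mu a_\mu$ counts defects: one for a hole or doublon, and two for a flipped spin. For a set $R$ of modes, $\cN_R$ denotes the number of defects in $R$.

We continue Eq.~\eqref{eq:H} to complex $z=(\lambda,h)$ in the convex domain
\begin{equation}
\Omega=\{(\lambda,h):\ 2W\,|\mathrm{Im}\,\lambda|<\mathrm{Re}\,h\}.
\end{equation}
For a complex antisymmetric matrix $Z$, let $\bra Z=\bra0\exp(\frac12\sum Z_{\mu\nu}a_\nu a_\mu)$. Call a vector $\psi$ of even parity \emph{stable} if $\langle Z|\psi\rangle\ne0$ whenever $\|Z\|<1$. The $\bra Z$ span the even covectors, so by Hurwitz's theorem a nonzero limit of stable vectors is stable. Permutations of modes preserve stability. So does $w^{\cN_R}$ for $|w|\le1$, since it multiplies rows and columns of $Z$ by $w$.

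Our first lemma is a version of the fermionic Lee-Yang theorem \cite{RMZT}. We prove it because we need it for Gaussian overlaps and complex $\lambda$.

\begin{lemma}\label{lem:stable}
For $z\in\Omega$ and $t\ge0$, the operator $e^{-tH(z)}$ preserves stability, even in the presence of extra spectator modes on which $H$ does not act.
\end{lemma}

\begin{proof}
By the Trotter formula we may treat the quadratic terms and each $\Pi_i$ separately.

Write the quadratic field term as $\sum F_{\mu\mu}a^\dagger_\mu a_\mu$ with $F$ diagonal. It equals $h/2$ on the system, and we give it a value $\delta>0$ on the spectators, letting $\delta\to0$ at the end. Using $\bra Za^\dagger_\mu=\bra Z\sum_\nu Z_{\mu\nu}a_\nu$, one finds that the quadratic evolution takes $\bra Z$ to a nonzero multiple of $\bra{Z(t)}$, where
\begin{equation}
\dot Z=-\left(\lambda\bar B+FZ+ZF+\lambda ZBZ\right).
\end{equation}
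Suppose $\|Z(t)\|$ reaches $1$ for the first time. Choose unit vectors with $Zu=v$ and $Z^\dagger v=u$ at that time. Then $\mathrm{Re}\,v^\dagger\dot Zu\ge0$. But $B^\dagger=-\bar B$, so
\begin{equation}
\mathrm{Re}\,v^\dagger\dot Zu=-\mathrm{Re}\left[v^\dagger Fv+u^\dagger Fu+(\lambda-\bar\lambda)\,v^\dagger\bar Bu\right].
\end{equation}
The last term in brackets has modulus at most $W|\mathrm{Im}\,\lambda|(\|u'\|^2+\|v'\|^2)$, where primes denote components on the system. The right side is therefore negative for $z\in\Omega$, a contradiction. Hence $\|Z(t)\|<1$ for all $t$.

For the interaction, let $R$ be the two modes of site $i$. If $\psi$ is stable and $\|Z\|<1$, then
\[
\bra Zw^{\cN_R}\ket\psi=C(1+w_1w)(1+w_2w),\qquad C\ne0,\quad |w_1|,|w_2|<1 .
\]
The operator $e^{-tU\Pi_i/2}$ multiplies the term linear in $w$ by $s=e^{-tU/2}\in(0,1]$. Setting $w=1$ gives
\[
\tfrac12C\left[(1+s)(1+w_1)(1+w_2)+(1-s)(1-w_1)(1-w_2)\right].
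\]
Each ratio $(1+w_k)/(1-w_k)$ has positive real part. Their product is then neither zero nor a negative real number, so the bracket cannot vanish.
\end{proof}

Taking limits of products, Lemma~\ref{lem:stable} extends to time-ordered imaginary-time evolution along any continuous path in $\Omega$.

\begin{lemma}\label{lem:entries}
Let $T$ be an even operator that preserves stability in the presence of one spectator mode. Then every entry of $T$ in the occupation basis satisfies $|T_{SS'}|\le|\bra0T\ket0|$.
\end{lemma}

\begin{proof}
If $|S|$ and $|S'|$ are both odd, add the spectator to both sets. We may thus assume both are even. Split $S$ and $S'$ into pairs, and let $Z$ and $Z'$ be antisymmetric with entries $\pm w$ on those pairs and zeros elsewhere. For $|w|<1$ the vector $\ket{Z'}=\exp(\frac12\sum Z'_{\mu\nu}a^\dagger_\mu a^\dagger_\nu)\ket0$ is stable, by the overlap formula $\langle Y|Z'\rangle^2=\det(1+Y^TZ')$. Hence the polynomial $w\mapsto\bra ZT\ket{Z'}$ has no zeros in the open unit disk. Its constant coefficient is $\bra0T\ket0$, and the coefficient of its highest possible power is $\pm T_{SS'}$. The claim follows.
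\end{proof}

Next we continue the ground state to $\Omega$. A \emph{chart} is a holomorphic map $x\mapsto z(x)$ from a strip $|\mathrm{Im}\,x|<\pi/2\omega$ into $\Omega$ that is real for real $x$. The \emph{length} of a curve in the strip is its hyperbolic length $\int\omega\,|dx|/\cos(\omega\,\mathrm{Im}\,x)$.

\begin{lemma}\label{lem:chi}
The ground-state energy extends holomorphically to $\Omega$, and there is a holomorphic covector $\chi(z)$ with $\chi H=E\chi$, $\chi\ket0=1$, and $\chi=\bra0$ at $\lambda=0$. For stable $\psi$ and a nonempty set $R$ of modes, let $P_R$ project onto $\cN_R=0$. Then
\begin{equation}
f_R(z)=\ln\frac{\chi(z)\psi}{\chi(z)P_R\psi}
\end{equation}
has a holomorphic branch on $\Omega$ that vanishes at $\lambda=0$. Along a curve in any chart, it changes by at most $|R|$ times the length.
\end{lemma}

\begin{proof}
Let $\chi_t(z)=\bra0e^{-tH(z)}/\bra0e^{-tH(z)}\ket0$. By Lemmas~\ref{lem:stable} and \ref{lem:entries}, its components are holomorphic and bounded by $1$. For real $z$, the same lemmas give $\mathrm{Tr}\,e^{-tH}\le4^N\bra0e^{-tH}\ket0$. So $\ket0$ overlaps the ground space, and $\chi_t$ converges to a ground-state covector as $t\to\infty$. By Vitali's theorem it converges on all of $\Omega$ to a holomorphic $\chi$. The equation $\chi H=E\chi$, with $E=\chi H\ket0$, extends from real $z$ by analyticity. At $\lambda=0$ we have $\bra0H=0$, so $\chi=\bra0$.

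For stable $\psi$, the functions $\chi_t(z)\psi$ have no zeros in $\Omega$. Their limit is nonzero at $\lambda=0$, so by Hurwitz's theorem it has no zeros either. Applying this to $w^{\cN_R}\psi$ with $|w|\le1$ gives
\[
\chi\,w^{\cN_R}\psi=(\chi P_R\psi)\prod_{k=1}^{|R|}(1+w_kw),\qquad|w_k|<1 .
\]
Take $f_R=\sum_k\ln(1+w_k)$ with principal logarithms. This is the integral of the logarithmic $w$-derivative from $0$ to $1$, so it is holomorphic in $z$ and vanishes at $\lambda=0$. Since $|\mathrm{Im}f_R|<|R|\pi/2$, the function $\exp(f_R/|R|)$ has positive real part. The Schwarz-Pick lemma then gives $|df_R/dx|\le|R|\,\omega/\cos(\omega\,\mathrm{Im}\,x)$.
\end{proof}

Because $\ket0$ has $N$ atoms and overlaps the ground space, $E$ is the ground-state energy at half filling. By continuity this also holds at $h=0$.

Define $D(z)=\sup_{R,\psi}|f_R(z)|/|R|$. It vanishes at $\lambda=0$ and changes by at most the length of a curve. Fix a starting field $h_0\ge2\pi W$. We use two charts: the \emph{tunneling chart} $z=(-x,h_0)$ with $\omega=\frac12$, and the \emph{field chart} $z=(1,e^x)$ with $\omega=1$. For $0\le\lambda\le1$ and $0<h\le h_0$ they give
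\begin{equation}\label{eq:D}
D(\lambda,h_0)\le\tfrac12,\qquad D(1,h)\le\tfrac12+\ln(h_0/h).
\end{equation}

\section{Adiabatic Ramps}\label{sec:ramps}

We allow the evolution to be interrupted by $Q$ \emph{faults}, at arbitrary given times and sites. A fault is any quantum channel whose Kraus operators act on the two modes of one site. Atom loss, spin flips, and dephasing are examples. We write $\Phi_t$ for the resulting Heisenberg evolution, so that the expectation of $O$ at time $t$ is that of $\Phi_t(O)$ in the initial state.

The terms of $H$ that touch one site have a spectrum of width at most $4W+U/2+h_0$, and the other terms commute with a fault on that site. Each fault therefore raises the energy immediately by at most
\begin{equation}
b=U/2+2h_0 .
\end{equation}
The difficulty is to bound the work that the ramp later does on the disturbed state.

\begin{theorem}[Amplification]\label{thm:amp}
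At $\lambda=1$, lower the field from $h_0\ge2\pi W$ to $h>0$ with a continuously differentiable ramp whose speed starts at $v$ and never increases. Let $\Lambda=1+\ln(h_0/h)$. Then, as operators on the full Fock space,
\begin{equation}\label{eq:amp}
\Phi\big(A(1,h)\big)\le\frac{e\,h_0}{h}\left[A(1,h_0)+12\,(N+Q)\,\Lambda^2\,\frac v{h_0}+Qb\right].
\end{equation}
\end{theorem}

This covers linear ramps and the exponential ramp shape of Ref.~\cite{MWH}. To obtain a complete protocol, start with the tunneling off and the field at $h_0$. Raise $\lambda$ linearly from $0$ to $1$ in time $\tau$. Then lower the field linearly to zero in a further time $\tau$.

\begin{theorem}[Cooling]\label{thm:cool}
Let $h_0\ge2\pi W$ and $h_0\tau\ge1$. Run this protocol from any state with $\langle\cN\rangle\le pN$, with at most $qN$ faults in total. Define
\begin{equation}\label{eq:eta}
\eta=(U+h_0)(2p+6q)+\frac{34(1+q)}{\tau}\left[1+\tfrac12\ln(h_0\tau)\right]^2 .
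\end{equation}
Then the final excess energy per site, relative to the zero-field ground state, satisfies
\begin{equation}\label{eq:cool}
\frac{\langle H(1,0)\rangle-E(1,0)}{N}\le\eta+4\sqrt{h_0\eta}\,.
\end{equation}
\end{theorem}

We prove the theorems by bounding an imaginary-time version of the ramp and then continuing that bound to real time. Fix a chart and write $A(x)$ for $A(z(x))$. Given a time-dependent generator $g(t)$, let $G$ be the map
\[
G\psi=\bigoplus_{\alpha_1,\dots,\alpha_Q}T_Q\,k^{(Q)}_{\alpha_Q}\cdots T_1\,k^{(1)}_{\alpha_1}\,T_0\,\psi .
\]
The $k^{(j)}_\alpha$ are the Kraus operators of fault $j$, and the $T_j$ solve $\dot T=-ig(t)T$ between faults. If $g$ is Hermitian, $G$ is an isometry.

\begin{lemma}[Imaginary time]\label{lem:imag}
Let $x(t)$ be a continuously differentiable curve of length $\mathcal L$ in the strip, on which $D\le D_1$. If $-ig(t)=-sA(x(t))$ with $s>0$, then
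\begin{equation}
\ln\|G\|\le(N+Q)\left(\ln8+2\mathcal L+2D_1\right).
\end{equation}
\end{lemma}

\begin{proof}
Expand each Kraus operator in the 16 matrix units of its site. Since $\sum_\alpha k_\alpha^\dagger k_\alpha=1$, the coefficients obey $\sum_{\alpha,m,n}|k_{\alpha,mn}|^2=4$, and so $\sum_\alpha(\sum_{m,n}|k_{\alpha,mn}|)^2\le64$. Thus $\|G\|\le8^Q\max\|T\|$, where $T$ ranges over products in which each fault is replaced by one matrix unit.

Now replace each fault by a swap of the site's two modes with two fresh modes. The resulting operator $\widetilde T$ preserves stability, with spectators, by Lemma~\ref{lem:stable}. Fixing the incoming and outgoing occupations of the fresh modes turns each swap into a matrix unit, up to a sign. Every entry of $T$ is therefore an entry of $\widetilde T$, up to a sign. Lemma~\ref{lem:entries} gives
\[
\|T\|\le4^N\,|\bra0T_QP_Q\cdots T_1P_1T_0\ket0|,
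\]
where $P_j$ projects the site of fault $j$ onto its vacuum.

Let $\psi_t$ be the stable vector obtained by applying this last product to $\ket0$ up to time $t$. We follow the number $\chi(z(x(t)))\,\psi_t$, which starts at $1$. Since $\chi A=0$, it changes between faults only through the motion of $\chi$. Apply Lemma~\ref{lem:chi} with $R$ the set of all $2N$ modes, for which $\chi P_R\psi=\langle0|\psi\rangle$ does not depend on $z$. It shows that this motion changes $\ln|\chi\psi_t|$ by at most $2N\mathcal L$ in total. Each projector changes it by at most $2D_1$. At the final time, $|\langle0|\psi\rangle|\le e^{2ND_1}|\chi\psi|$. Adding these contributions proves the lemma.
\end{proof}

The bound does not depend on $s$ or on the duration of the path. This is what makes the next estimate useful for slow ramps.

\begin{lemma}[Real time]\label{lem:real}
Let $\kappa>\omega$, and suppose that $\|H(z(x))\|=O(e^{\beta|\mathrm{Re}\,x|})$ in the strip for some $0\le\beta<\kappa$. Let $x(t)$, $0\le t\le\tau$, be a real, continuously differentiable path of total variation at most $\ell$, on which $D\le D_0$. Then the physical evolution along this path, with at most $Q$ faults, satisfies
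\begin{equation}\label{eq:X}
X\equiv\int_0^\tau\Phi_t\big(\kappa A+\partial_xA\big)\,dt\ \ge\ -(N+Q)\,\Gamma,
\end{equation}
where
\begin{equation}\label{eq:Gamma}
\Gamma=\kappa\left(2+\frac{2L}\pi\right),\qquad L=\ln8+2D_0+\frac{\omega\,(2\ell\kappa+\pi)}{\kappa-\omega}.
\end{equation}
\end{lemma}

\begin{proof}
Let $G(\zeta)$ be built from the generator
\begin{equation}
g(t)=e^{\kappa\zeta}A\big(x(t)+\zeta\big),\qquad\zeta=r-iy,\quad0\le y\le y_0=\frac\pi{2\kappa}.
\end{equation}
Since $\kappa>\omega$, the shifted path stays inside the chart. So $G(\zeta)$ is holomorphic and $\ln\|G(\zeta)\|$ is subharmonic.

On the edge $y=0$ the generator is Hermitian, and $\ln\|G\|=0$.

On the edge $y=y_0$ we have $-ig=-e^{\kappa r}A$, which is imaginary-time evolution. The inequality $\cos(\pi u/2)\ge1-u$ on $[0,1]$ shows that the length density is at most $\rho=\omega\kappa/(\kappa-\omega)$ for $0\le y\le y_0$. The shifted path thus has length at most $\ell\rho$, and on it $D\le D_0+\omega|r|+y_0\rho$. Lemma~\ref{lem:imag} gives
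\[
\ln\|G\|\le(N+Q)(L+2\omega|r|)\le(N+Q)(L+2\cosh\kappa r).
\]

In between, $|E|\le\|H\|$ implies $\ln\|G\|\le Ce^{(\kappa+\beta)|r|}$ for some constant $C$. Because $\kappa+\beta<2\kappa=\pi/y_0$, the Phragm\'en-Lindel\"of principle applies. Comparing with a harmonic function that dominates both edge bounds, we obtain
\begin{equation}\label{eq:PL}
\ln\|G(r-iy)\|\le(N+Q)\left[\frac{Ly}{y_0}+2\cosh(\kappa r)\sin(\kappa y)\right].
\end{equation}

Finally, Duhamel's formula gives $G(0)^\dagger\partial_\zeta G(0)=-iX$. For any unit vector $\psi$, therefore, $\ln\|G(-iy)\psi\|=-y\langle\psi|X|\psi\rangle+O(y^2)$. Setting $r=0$ in Eq.~\eqref{eq:PL}, dividing by $y$, and letting $y\to0$ proves Eq.~\eqref{eq:X}.
\end{proof}

Lemma~\ref{lem:real} converts into an energy bound as follows. Suppose that $\dot x\le0$ and that $w(t)=|\dot x|e^{\kappa x}$ is nonincreasing. Between faults,
\[
\frac d{dt}\Phi_t\big(e^{\kappa x}A\big)=-w(t)\,\Phi_t(\kappa A+\partial_xA),
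\]
and each fault adds at most $e^{\kappa x(0)}b$. The function $w$ is a positive combination of indicator functions of intervals $[0,t']$, with total weight $w(0)$. Applying Eq.~\eqref{eq:X} on each interval, with $\ell=x(0)-x(\tau)$, gives
\begin{equation}\label{eq:master}
\Phi_\tau\big(A(x(\tau))\big)\le e^{\kappa\ell}\Big[A(x(0))+(N+Q)\,\Gamma\,|\dot x(0)|+Qb\Big].
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:amp}]
Use the field chart, for which $\omega=\beta=1$, and choose $\kappa=1+1/\Lambda$. The weight $w=|\dot h|\,h^{\kappa-1}$ is nonincreasing, and $|\dot x(0)|=v/h_0$. We have $\ell=\Lambda-1$, and $D_0=\Lambda-\frac12$ by Eq.~\eqref{eq:D}. Hence
\[
L=2\Lambda^2+(2+\pi)\Lambda+\ln8-3\le(4+\pi)\Lambda^2-0.92 .
\]
Since $\kappa\le2$ and $\Lambda\ge1$, this gives $\Gamma\le12\Lambda^2$. Also $e^{\kappa\ell}\le e\,h_0/h$. Equation~\eqref{eq:master} is then Eq.~\eqref{eq:amp}.
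\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cool}]
Initially $A(0,h_0)\le\frac12(U+h_0)\cN$. For the first stage use the tunneling chart, with $\omega=\beta=D_0=\frac12$ and $\kappa=\ell=1$. The weight $w=e^{-\lambda}/\tau$ is decreasing. Here $L=\ln8+3+\pi$, so $\Gamma<8$. If $q_1N$ faults occur in this stage, Eq.~\eqref{eq:master} bounds the excess energy per site at its end by
\[
\varepsilon_0=e\left[\tfrac12(U+h_0)p+8(1+q)/\tau+q_1b\right].
\]

In the second stage $v=h_0/\tau$. For $\sqrt{h_0/\tau}\le h\le h_0$ we have $\Lambda\le1+\frac12\ln(h_0\tau)$, and therefore
\[
\varepsilon_0+12(1+q)\Lambda^2/\tau+(q-q_1)b\le\eta .
\]
Theorem~\ref{thm:amp} now shows that, when the field reaches such a value $h$,
\begin{equation}\label{eq:mid}
\langle A(1,h)\rangle/N\le e\,h_0\eta/h .
\end{equation}

Since $\|M\|\le N/2$, we have $\|\partial_hA\|\le N$. The rest of the ramp thus adds at most $h$ per site through work, and at most $qb\le\eta$ through faults. Choose $h=\sqrt{e\,h_0\eta}$, which exceeds $\sqrt{h_0/\tau}$. If $h\le h_0$, the total is at most $\eta+2h$. If $h>h_0$, the same estimate applied to the whole second stage gives $\varepsilon_0+(q-q_1)b+h_0\le\eta+h$. Both are below $\eta+4\sqrt{h_0\eta}$.
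\end{proof}

The protocol also produces magnetic order. The variational principle $\langle H(1,0)\rangle\ge E(1,0)$, combined with Eq.~\eqref{eq:mid}, gives
\begin{equation}\label{eq:order}
\frac{\langle M\rangle}N\ge m_N(h)-\frac{e\,h_0\eta}{h^2},\qquad m_N(h)=\frac12-\frac{E(1,h)-E(1,0)}{hN}.
\end{equation}
In the thermodynamic limit, concavity of $E$ implies that $m_N(h)$ is at least the spontaneous staggered magnetization $m_s$ of the zero-field ground state. For $\eta\le h_0$, stop the ramp at $h=(h_0^3\eta)^{1/4}$ and switch the field off suddenly. The resulting state has excess energy per site at most $(1+e)h$ and staggered magnetization at least $m_s-e\sqrt{\eta/h_0}$. Wherever $m_s>0$, a size-independent ramp therefore prepares a low-energy state with nearly the full N\'eel order, even at nonzero entropy per site.

The factor $h_0/h$ has a simple spectral meaning. Apply Eq.~\eqref{eq:X} to a constant path without faults, in a nondegenerate eigenstate with excitation energy $\Delta(h)$. Letting $\tau\to\infty$ and then $\kappa\to1$ gives $-h\,d\Delta/dh\le\Delta$. No excitation energy can grow faster than $1/h$ as the field is lowered. Theorem~\ref{thm:amp} extends this to ramps that are far too fast to follow individual levels.

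\section{Experimental Realizability}\label{sec:experiment}

For the usual Hubbard model, no staggered field is needed. Take the setup of Ref.~\cite{MWH}, with a uniform transverse field $-h\sum_iS^x_i$ and spins initially polarized along it, but choose $J_\downarrow=-J_\uparrow$. The transformation $c_{i\downarrow}\to\xi_ic_{i\downarrow}$ makes the two tunnelings equal and the field staggered. A global spin rotation then turns the Hamiltonian into $H(\lambda,h)$, up to a constant, and the polarized state into $\ket0$. Both theorems apply unchanged.

At zero field this system differs from the $SU(2)$-symmetric model only by on-site phases, which do not affect densities or $S^z$ correlations. The second stage envisaged in Ref.~\cite{MWH}, in which the tunnelings are made equal, is then unnecessary. Control of the relative sign of the tunnelings has been demonstrated with a modulated field gradient \cite{Jotzu}. To target a model with $|J_\uparrow|\ne|J_\downarrow|$, one applies the staggered field directly.

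The initial state enters only through $p$, which site-resolved imaging can measure. Defects may be clustered or entangled. For the Gibbs state of $H(0,h_0)$ at temperature $T_i$ (with $k_B=1$), one has $p\le4e^{-h_0/2T_i}$.

Heating can be modeled by faults that occur at a rate $\gamma$ per site. The right side of Eq.~\eqref{eq:cool} is concave in $q$, so the bound holds on average with $q=2\gamma\tau$. At fixed $U$ and $h_0$, choosing $\tau\propto\gamma^{-1/2}$ gives an excess energy per site $O(\sqrt p+\gamma^{1/4})$, up to a logarithm. This holds in every dimension and without error correction.

The constants are those of a worst-case bound. On the square lattice with $U=8J$ and $h_0=8\pi J$, the defect term alone is about $160J\sqrt p$. The theorems thus establish scaling laws and thresholds, but do not predict the performance of present experiments. They also assume a homogeneous chemical potential and no tunneling within a sublattice.

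\section{Conclusions}\label{sec:conclusions}

We have proved that adiabatic demagnetization reaches low energy densities of the half-filled Hubbard model from states of nonzero entropy and in the presence of heating. The result holds at every repulsion, on every bipartite lattice, and in a time independent of the system size. It rests on one inequality: lowering the field amplifies the excess energy of any state by at most a constant times the field ratio, apart from terms controlled by the ramp speed and the number of faults.

Several questions remain open. We bound the energy and the order parameter, not the ground-state fidelity or a thermodynamic temperature. We do not know whether $\sqrt p$ can be improved to $p$, and shaped ramps may improve the dependence on $\tau$. Our method does not apply to the original ramp of Ref.~\cite{MWH}, with two positive tunnelings and only a uniform field. Nor does it reach the doped ground state, for which the Lee-Yang region is not known to extend to zero field.

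\begin{thebibliography}{99}
\bibitem{Lubasch} M. Lubasch, V. Murg, U. Schneider, J. I. Cirac, and M. C. Ba\~nuls, Phys. Rev. Lett. \textbf{107}, 165301 (2011).
\bibitem{Xu} M. Xu \emph{et al.}, A neutral-atom Hubbard quantum simulator in the cryogenic regime, Nature \textbf{642}, 909 (2025).
\bibitem{MWH} A. E. Mirasola, M. L. Wall, and K. R. A. Hazzard, Cooling fermions in an optical lattice by adiabatic demagnetization, arXiv:1806.02948.
\bibitem{Sorensen} A. S. S{\o}rensen, E. Altman, M. Gullans, J. V. Porto, M. D. Lukin, and E. Demler, Phys. Rev. A \textbf{81}, 061603(R) (2010).
\bibitem{Ojekhile} M. Ojekhile, R. H\"oppner, H. Moritz, and L. Mathey, Sudden and slow quenches into the antiferromagnetic phase of ultracold fermions, arXiv:1308.5680.
\bibitem{RT} C. Rayudu and J. Takahashi, Spectral gap of Lee-Yang Hamiltonians, arXiv:2607.10765.
\bibitem{BGLW} S. Bravyi, D. Gosset, Y. Liu, and B. Wong, Efficient quantum algorithm for Heisenberg spin systems, arXiv:2607.14401.
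\bibitem{RMZT} C. Rayudu, T. Misawa, A. Zhao, and J. Takahashi, Lee-Yang theorem for fermions, arXiv:2609.23942.
\bibitem{BDF} S. Bachmann, W. De Roeck, and M. Fraas, Adiabatic theorem for quantum spin systems, arXiv:1612.01505.
\bibitem{BMY} S. Bachmann, M. Maier, and A. Young, Stretched-exponentially sharp local counterdiabatic driving, arXiv:2612.35653.
\bibitem{GLMP} R. L. Greenblatt, M. Lange, G. Marcelli, and M. Porta, Adiabatic evolution of low-temperature many-body systems, arXiv:2211.16836.
\bibitem{Schiffer} B. F. Schiffer, A. Franco Rubio, R. Trivedi, and J. I. Cirac, The quantum adiabatic algorithm suppresses the proliferation of errors, arXiv:2404.15397.
\bibitem{Asano} T. Asano, J. Phys. Soc. Jpn. \textbf{29}, 350 (1970); M. Suzuki and M. E. Fisher, J. Math. Phys. \textbf{12}, 235 (1971).
\bibitem{WBGL} B. Wong, S. Bravyi, D. Gosset, and Y. Liu, Lee-Yang tensors and Hamiltonian complexity, arXiv:2602.03605.
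\bibitem{Dykhne} A. M. Dykhne, Sov. Phys. JETP \textbf{14}, 941 (1962); J. P. Davis and P. Pechukas, J. Chem. Phys. \textbf{64}, 3129 (1976).
\bibitem{Jotzu} G. Jotzu \emph{et al.}, Creating state-dependent lattices for ultracold fermions by magnetic gradient modulation, arXiv:1504.05573.
\end{thebibliography}

\end{document}
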